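# Baxter Q-Operators for Simple Lie Algebras and Completeness of the Bethe Ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Baxter Q-operators for rational spin chains based on an arbitrary simple Lie algebra, one for each Weyl image of each fundamental weight. For every regular twist and every tensor product of finite-dimensional irreducible Yangian modules, they are polynomial up to an exponential factor, satisfy the full QQ-system, and determine all transfer matrices. In types A, D and E we also prove the converse. The eigenstates of a suitably ordered chain of fundamental modules are in bijection with the polynomial solutions of the QQ-system, for all inhomogeneities and all regular twists.

## 1 Introduction and Overview

Baxter's Q-operators [1] turn the diagonalization of an integrable spin chain into a problem about polynomials. Two statements are needed for this to solve the model. Every eigenstate must produce polynomials obeying certain functional equations, and every polynomial solution of these equations must come from exactly one eigenstate.

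For the twisted $\mathfrak{sl}(n)$ chain in the vector representation, Bazhanov, Frassek, Łukowski, Meneghelli and Staudacher [2] established the first statement at the level of operators. They built $2^n$ Q-operators from oscillator solutions of the Yang–Baxter equation, expressed the transfer matrices through them, and derived the Hirota equations. The second statement is known for that chain from the work of Mukhin, Tarasov and Varchenko [3], see also [4]. These proofs use evaluation homomorphisms and Wronskian determinants, which are special to type A. Here we prove the first statement for every simple Lie algebra and the second for every simply laced one.

Let $\mathfrak g$ be a complex simple Lie algebra with Cartan subalgebra $\mathfrak h$, Weyl group $W$, simple roots $\alpha_i$ and fundamental weights $\omega_i$, $i\in I$. Write $(\alpha_i,\alpha_j)=d_ia_{ij}$, with $d_i=1$ for short roots. Throughout, the twist $\Phi\in\mathfrak h$ is *regular*, meaning that $e^{\alpha(\Phi)}\ne1$ for all roots $\alpha$. Let $\mathcal R(z)$ be the universal R-matrix of the Yangian $\mathcal Y=Y(\mathfrak g)$. Each finite-dimensional $\mathcal Y$-module $V$ defines a transfer matrix
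$$\mathbf T_V(z)=\mathrm{Tr}_V\big\{(e^{\Phi}\otimes1)\,\mathcal R(z)\big\}\in\mathcal Y[[z^{-1}]].\tag{1.1}$$
The coefficients of these series generate a commutative algebra $\mathcal B$, the Bethe algebra.

The quantum space $\mathcal H$ is either a finite-dimensional highest weight module or a tensor product of finite-dimensional irreducible modules. Its Drinfeld polynomials are $P_i(z)$, and its highest weight is $\lambda=\sum_i(\deg P_i)\,\omega_i$. By a *chain* we mean a product of fundamental modules,
$$\mathcal H=V_{i_1}(a_1)\otimes\cdots\otimes V_{i_L}(a_L),\qquad P_i(z)=\prod_{l:\,i_l=i}(z-a_l).\tag{1.2}$$

The Q-functions are labelled by the weights $\gamma\in W\omega_i$, $i\in I$, and have the form
$$Q_\gamma(z)=e^{-z\gamma(\Phi)/d_i}\,q_\gamma(z).\tag{1.3}$$
The *QQ-system* consists of the following equations, for all $w\in W$ and $i\in I$:
$$Q_{w\omega_i}(z-\tfrac{d_i}2)\,Q_{ws_i\omega_i}(z+\tfrac{d_i}2)-Q_{w\omega_i}(z+\tfrac{d_i}2)\,Q_{ws_i\omega_i}(z-\tfrac{d_i}2)=2\sinh\tfrac{w\alpha_i(\Phi)}2\;P_i(z)\,N_i^w(z),\tag{1.4}$$
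where
$$N_i^w(z)=\prod_{j\ne i}\ \prod_{k=1}^{-a_{ij}}Q_{w\omega_j}\Big(z+d_i\big(k+\tfrac{a_{ij}-1}2\big)\Big).$$
A *polynomial solution* is one in which all $q_\gamma$ are monic polynomials. For the vector chain of $\mathfrak{sl}(n)$, the labels $\gamma$ correspond to the proper non-empty subsets of $\{1,\dots,n\}$, and (1.4) is the Hirota equation of [2] up to conventions.

**Theorem 1.** *Let $\mathfrak g$ be any simple Lie algebra. There are operators $\mathbf Q_\gamma(z)$ on $\mathcal H$ of the form (1.3), with coefficients in the image of $\mathcal B$, which have the following properties.*

*(a) On the weight space $\mathcal H_\mu$, the operator $\mathbf q_\gamma(z)$, $\gamma\in W\omega_i$, is a monic polynomial of degree $\big((\omega_i,\lambda)-(\gamma,\mu)\big)/d_i$. Its coefficients are rational in the $e^{\alpha_j(\Phi)}$ and have no poles at regular twists.*

*(b) The operators satisfy (1.4).*

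*(c) For every $V$ and every $w\in W$, the transfer matrix $\mathbf T_V(z)$ is obtained from the $q$-character of $V$ by the substitution*
$$Y_{i,a}\mapsto\varphi_i(z+a)\,\frac{\mathbf Q_{w\omega_i}(z+a-d_i/2)}{\mathbf Q_{w\omega_i}(z+a+d_i/2)}.$$
*The scalar series $\varphi_i$, defined in Section 2, depend only on the Drinfeld polynomials.*

**Theorem 2.** *Let $\mathfrak g$ be of type A, D or E, and let the chain (1.2) be a highest weight module. Then every joint eigenspace of $\mathcal B$ in $\mathcal H$ is one-dimensional. Taking eigenvalues of the $\mathbf Q_\gamma(z)$ is a bijection from these eigenspaces onto the polynomial solutions of (1.4).*

The hypothesis on the chain only fixes the order of its sites. It holds when the sites are sorted by $\mathrm{Re}\,a_l$ in the appropriate direction, and in particular when all $a_l$ are equal [16]. Coinciding Bethe roots and exact strings are allowed. For special complex parameters $\mathcal B$ may have Jordan blocks, but this does not happen for the closest relatives of the chain in [2].

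**Corollary.** *Let $\mathfrak g$ be simply laced and $\omega_k$ minuscule. Let $\mathcal H=V_k(0)^{\otimes L}$, and let all $\alpha(\Phi)$ be imaginary. Then $\mathcal B$ is diagonalizable with simple spectrum. The number of polynomial solutions with $\deg q_{\omega_i}=m_i$ is $\dim\mathcal H_{\lambda-\sum m_i\alpha_i}$.*

Thus there are exactly $(2r)^L$ solutions for the vector chain of $\mathfrak{so}(2r)$, $27^L$ for $E_6$, and $56^L$ for $E_7$.

Let us compare these results with earlier work. Outside type A, oscillator constructions of Q-operators are available for particular nodes of the Dynkin diagram [5, 6, 7]. Extended Q-systems for simply laced chains were proposed in [7, 8]. Ekhammar and Volin [9] conjectured their completeness for periodic $\mathfrak{so}(2r)$ chains, and noted that completeness was not known there even in generic position.

For quantum affine algebras, Frenkel and Hernandez proved the analogues of polynomiality and of (c) for $w=1$, with the twist as a formal variable [10]. They raised the problem of polynomiality for general $w$ in [11, 12]. For Yangians, Baxter relations in the Grothendieck ring were found by Zhang [13], and polynomiality of the abelian Baxter operators was proved by Gautam and Wendlandt [14]. The full QQ-system in the Grothendieck ring of simply laced shifted Yangians was recently established in [15]. To our knowledge, Theorem 1 is new in this generality, and Theorem 2 is new in types D and E.

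We reverse the order of steps in [2]. The Q-operators are first solved for in terms of the transfer matrices, and only then shown to be polynomial (Sections 3 and 4). For the converse we add sites to the chain until the Bethe equations define an irreducible variety, and then send these sites to infinity (Section 5). The group symmetry of the QQ-system lets this argument reach the singular solutions as well (Section 6).

## 2 The R-matrix and Representations of Yangians

This section collects the published results on which the construction rests. We follow the conventions of [18] with $\hbar=1$, and identify $\mathfrak h$ with $\mathfrak h^*$.

The Yangian has generators $x^\pm_{i,r}$ and $\xi_{i,r}$, $r\ge0$, which generate subalgebras $\mathcal Y^\pm$ and $\mathcal Y^0$. Put $\xi_i(u)=1+\sum_r\xi_{i,r}u^{-r-1}$. The shift automorphism $\tau_a$ sends $\xi_i(u)$ to $\xi_i(u-a)$, and $V(a)$ is the pullback of $V$ by $\tau_a$. Giving degree $r$ to the generators with index $r$ defines a filtration $F_r\mathcal Y$. The associated graded Hopf algebra is $U(\mathfrak g[t])$.

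**The universal R-matrix** [17, 18]. The series $\mathcal R(z)\in1+z^{-1}\mathcal Y^{\otimes2}[[z^{-1}]]$ is the unique one that conjugates $(\tau_z\otimes1)\Delta$ to $(\tau_z\otimes1)\Delta^{\rm op}$ and satisfies
$$(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23},\qquad(1\otimes\Delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}.$$
It obeys $(\tau_a\otimes\tau_b)\mathcal R(z)=\mathcal R(z+a-b)$. Hence $V\mapsto\mathbf T_V(z)$ is a homomorphism of the Grothendieck ring, and $\mathbf T_{V(a)}(z)=\mathbf T_V(z+a)$.

The coefficient of $z^{-n}$ in $\mathcal R(z)$ has filtration degree $n-1$ and symbol $\Omega\,(t_2-t_1)^{n-1}$, where $\Omega$ is the Casimir tensor. On a product of two irreducible modules, $\mathcal R(z)$ becomes rational after division by its eigenvalue on the product of the highest vectors.

**The Gauss decomposition** [18]. One has $\mathcal R=\mathcal R^+\mathcal R^0\mathcal R^-$. The coefficients of $\mathcal R^\pm-1$ lie in the sum of the weight components $\mathcal Y^\pm_{\pm\beta}\otimes\mathcal Y^\mp_{\mp\beta}$ with $\beta>0$. The logarithm of $\mathcal R^0$ is bilinear in the coefficients of the series $\log\xi_i(u)$. The factor $\mathcal R^0$ has the same translation property as $\mathcal R$, and $\mathcal R^0_{21}(-z)=\mathcal R^0(z)^{-1}$.

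Moreover, $\mathcal R^0$ intertwines the deformed Drinfeld coproduct with its opposite. The component of weight $(0,-\alpha_j)$ of this relation is
$$\mathcal R^0(z)\,(1\otimes x^-_{j,r})\,\mathcal R^0(z)^{-1}=\xi_j(\sigma-z)\otimes x^-_{j,r}.\tag{2.1}$$
Here the right side is expanded in $z^{-1}$, and $\sigma^p$ replaces $x^-_{j,r}$ by $x^-_{j,r+p}$.

**$q$-characters.** An $\ell$-weight is a character $\Psi$ of $\mathcal Y^0$, recorded by its values $\Psi_j(u)$ on the $\xi_j(u)$. The basic ones are
$$(Y_{i,a})_j(u)=\Big(\frac{u-a+d_i/2}{u-a-d_i/2}\Big)^{\delta_{ij}},\qquad(A_{i,a})_j(u)=\frac{u-a+(\alpha_i,\alpha_j)/2}{u-a-(\alpha_i,\alpha_j)/2}.$$
The module $V_i(a)$ has highest $\ell$-weight $Y_{i,a}$, and we put $V_i=V_i(0)$. The highest $\ell$-weight $\Psi_P$ of $\mathcal H$ has components $P_i(u+\frac{d_i}2)/P_i(u-\frac{d_i}2)$.

The following facts are proved in [19, 20, 21]. Those stated there for quantum loop algebras pass to Yangians by [22]. The Grothendieck ring is generated by the $V_i(a)$, and the $q$-character $\chi_q$ is an injective ring homomorphism. The $q$-character of an irreducible module is its highest $\ell$-weight times a polynomial in the $A_{j,a}^{-1}$ with constant term 1. For every $i$,
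$$\chi_q(V)\in\mathbb Z\big[\,Y_{j,a}^{\pm1}\ (j\ne i),\ \ Y_{i,a-d_i/2}(1+A_{i,a}^{-1})\,\big]_{a\in\mathbb C}.\tag{2.2}$$

**Kirillov–Reshetikhin modules.** Fix $i$, and let $M_k$ be the irreducible module with highest $\ell$-weight
$$\Psi^{(k)}=\prod_{p=1}^kY_{i,-(p-\frac12)d_i},\qquad\Psi^{(k)}_j(u)=\Big(\frac{u+kd_i}u\Big)^{\delta_{ij}}.$$
The *depth* of a weight $k\omega_i-\beta$ is the height of $\beta$. We use the inductive system of Hernandez and Jimbo [23] in the form given by Zhang [13, §§2–3]. For fixed $n$ and all large $k$, the subspaces of depth at most $n$ in $M_k$ can be identified with one graded vector space. Under this identification, $x^+_{j,r}$ and $\xi_j(u)/\Psi_j^{(k)}(u)$ are independent of $k$. The operators $x^-_{j,r}$, acting from depth less than $n$, are polynomials in $k$ of degree at most one.

**The scalar factors.** For a tuple of series $Z=(Z_i(z))$, let $\chi[Z]$ denote the result of substituting $Y_{i,a}\mapsto Z_i(z+a)$ in $\chi$. The series $\rho_\Psi(z)=(\Psi\otimes1)\mathcal R^0(z)$ is multiplicative in $\Psi$.

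Apply (2.1) to the highest vector of $V_j(a-d_j/2)$, where $\sigma$ acts as $a$. This gives $(1\otimes A_{j,a}^{-1})\mathcal R^0(z)=\xi_j(a-z)$, and therefore $\rho_{A_{j,0}}(z)=\xi_j(z)$. Consequently the series $\varphi_i(z)=\Psi_P(\rho_{Y_{i,0}}(z))$ satisfy
$$A_{i,0}[\varphi]=\frac{P_i(z+d_i/2)}{P_i(z-d_i/2)}.\tag{2.3}$$
Since the Cartan matrix is invertible, (2.3) determines the $\varphi_i\in1+z^{-1}\mathbb C[[z^{-1}]]$ uniquely.

We abbreviate $Q_i=Q_{\omega_i}$, $q_i=q_{\omega_i}$, $N_i=N_i^1$ and $K_i=P_iN_i$. The product in $N_i(z+\frac{d_i}2)/N_i(z-\frac{d_i}2)$ telescopes, so (2.3) gives
$$A_{i,0}[Z^Q]=\frac{K_i(z+d_i/2)}{K_i(z-d_i/2)}\,\frac{Q_i(z-d_i)}{Q_i(z+d_i)},\qquad\text{where}\quad Z^Q_i(z)=\varphi_i(z)\frac{Q_i(z-d_i/2)}{Q_i(z+d_i/2)}.\tag{2.4}$$

## 3 Construction of the Q-operators

We begin by reading the Baxter relations as equations for the Q-operators.

**Lemma 1.** *Let $\mathcal C$ be a commutative algebra, and let $t_j(z)\in\mathcal C[[z^{-1}]]$ have constant term $\mathrm{Tr}_{V_j}e^\Phi$. For each $w\in W$, the equations $\chi_q(V_j)[Z]=t_j(z)$, $j\in I$, have a unique solution $Z_i\in\mathcal C[[z^{-1}]]$ with constant terms $e^{w\omega_i(\Phi)}$.*

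*Proof.* Replacing $\Phi$ by $w^{-1}\Phi$, we may take $w=1$. Put $Z_i=e^{\omega_i(\Phi)}y_i(z)$ with $y_i(z)=1+\sum_{n\ge1}y_i^{(n)}z^{-n}$. The coefficient of $z^{-n}$ in the $j$-th equation gives
$$\sum_iJ_{ji}\,y_i^{(n)}=e^{-\omega_j(\Phi)}t_j^{(n)}+\cdots,\qquad J_{ji}=\sum_\nu\dim(V_j)_\nu\,e^{(\nu-\omega_j)(\Phi)}\,\nu(\alpha_i^\vee).\tag{3.1}$$
The dots stand for a linear combination of products $y^{(n_1)}\cdots y^{(n_p)}$ with all $n_s<n$ and $\sum n_s\le n$.

The character of $V_j$ is the $j$-th fundamental character of $\mathfrak g$ plus a polynomial in fundamental characters of smaller height. The Jacobian of the fundamental characters is the Weyl denominator [24, §8]. Hence $\det J=\prod_{\alpha>0}(1-e^{-\alpha(\Phi)})\ne0$, and (3.1) is solved recursively. ∎

Take $\mathcal C=\mathcal B$ and $t_j=\mathbf T_{V_j}$, and call the solution $\mathbf Z^w$. Since the $V_j(a)$ generate the Grothendieck ring,
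$$\mathbf T_V(z)=\chi_q(V)[\mathbf Z^w]\qquad\text{for all }V\text{ and }w.\tag{3.2}$$
Write $\mathbf Z_i^1=e^{\omega_i(\Phi)}\mathbf y_i(z)$. By (3.2), the coefficients $\mathbf y_i^{(n)}$ generate $\mathcal B$.

The recursion (3.1) has two further consequences. First, let $\mathcal O$ be the polynomial ring in the variables $\zeta_j=e^{-\alpha_j(\Phi)}$, localized at $\det J$. Then $\mathbf y_i^{(n)}\in\mathcal O\otimes\mathcal Y$. Second,
$$\mathbf y_i^{(n)}\in F_{n-1}\mathcal Y,\qquad\text{with symbol }\ \omega_i\,t^{n-1}\in\mathfrak h[t].\tag{3.3}$$
Indeed, by induction the dots in (3.1) lie in $F_{n-2}\mathcal Y$. The other term on the right has symbol $\sum_iJ_{ji}\,\omega_it^{n-1}$, by the formula for the symbol of $\mathcal R$. In particular $\mathbf y_i^{(1)}=\omega_i$, so $\mathfrak h\subset\mathcal B$. The classical limit of $\mathcal B$, and the role of the Jacobian in it, are known from the work of Ilin and Rybnikov [25].

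Now restrict to $\mathcal H_\mu$ with $\mu=\lambda-\sum m_i\alpha_i$. There $\mathbf y_i/\varphi_i=1-d_im_iz^{-1}+\cdots$. Taking logarithms shows that there is a unique series $\mathbf q_i(z)=z^{m_i}(1+O(z^{-1}))$, with coefficients in the image of $\mathcal B$, such that
$$\mathbf y_i(z)=\varphi_i(z)\,\frac{\mathbf q_i(z-d_i/2)}{\mathbf q_i(z+d_i/2)}.\tag{3.4}$$
Its coefficients lie in $\mathcal O\otimes\mathrm{End}\,\mathcal H_\mu$. We define $\mathbf Q_i$ by (1.3), so that $\mathbf Z^1=Z^{\mathbf Q}$ on $\mathcal H$.

**Lemma 2.** *The series $\mathbf q_i(z)$ is a polynomial.*

The proof uses the auxiliary spin as the argument of the Q-operator, an idea taken from Felder and Zhang [26]. The treatment of $\mathcal R^0$ follows [10, 14].

*Proof.* First let $\mathcal H$ be a highest weight module with highest vector $v_0$, and let $h$ be the largest height of a difference of two of its weights. Put $c_k(z)=\Psi_P(\rho_{\Psi^{(k)}}(z))$. For $V=M_k$, the highest monomial in (3.2) telescopes, and we obtain
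$$c_k(z)^{-1}e^{-k\omega_i(\Phi)}\,\mathbf T_{M_k}(z)=\mathbf q_i(z-kd_i)\,\mathbf q_i(z)^{-1}\,\mathbf S_k(z).\tag{3.5}$$
Here $\mathbf S_k=(\chi_q(M_k)/\Psi^{(k)})[\mathbf Z^1]$. This is an identity over $\mathcal O$.

Let $\mathfrak m\subset\mathcal O$ be the ideal generated by the $\zeta_j$. Fix $n$, reduce (3.5) modulo $\mathfrak m^{n+1}$, and let $k$ be large. Each $A_{j,a}^{-1}[\mathbf Z^1]$ is divisible by $\zeta_j$. Hence $\mathbf S_k$ becomes invertible and independent of $k$.

On the left side, only the weight spaces of $M_k$ of depth at most $n$ contribute to the trace. Only the components of $\mathcal R^\pm$ with $\beta$ of height at most $h$ act non-trivially on $\mathcal H$. The calculation therefore takes place in depth at most $n+h$, where the spaces $M_k$ are identified. There the matrix elements of each of $\mathcal R^\pm$ are polynomials in $k$ of degree at most $h$.

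By bilinearity of its logarithm, $\mathcal R^0$ is a $k$-independent operator times $1\otimes\rho_{\Psi^{(k)}}(z)$. The space $\mathcal H$ is spanned by vectors $x^-_{j_1,r_1}\cdots x^-_{j_p,r_p}v_0$ with $p\le h$. By (2.1), the operator $c_k^{-1}\rho_{\Psi^{(k)}}$ acts on such a vector by
$$\prod_{s:\,j_s=i}\frac{z-kd_i-\sigma_s}{z-\sigma_s},$$
where $\sigma_s$ raises the index $r_s$. This also has degree at most $h$ in $k$.

It follows that, modulo $\mathfrak m^{n+1}$, each coefficient of $\mathbf q_i(z-kd_i)$ agrees for large integers $k$ with a polynomial of degree at most $3h$. These coefficients are themselves polynomials in $k$, given by Taylor's formula. Hence $\partial_z^{3h+1}\mathbf q_i\equiv0$ modulo $\mathfrak m^{n+1}$. Since $n$ is arbitrary and $\bigcap_n\mathfrak m^n=0$, this derivative vanishes. So $\mathbf q_i$ contains no negative powers of $z$.

A tensor product of irreducible modules becomes irreducible after generic shifts of its factors [14]. The coefficients of $\mathbf q_i$ are polynomials in these shifts, so the result extends to all such products. ∎

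## 4 Functional Relations

Let $G$ be the simply connected group of $\mathfrak g$, and let $\dot w\in G$ represent $w$. Since $\mathcal R$ commutes with the diagonal action of $G$, on $\mathcal H$ we have
$$\dot w\,\mathbf T_V(z;w^{-1}\Phi)\,\dot w^{-1}=\mathbf T_V(z;\Phi).$$
Define
$$\mathbf Q_i^w(z;\Phi)=\dot w\,\mathbf Q_i(z;w^{-1}\Phi)\,\dot w^{-1}.\tag{4.1}$$
These operators have coefficients in the image of $\mathcal B$. They have the form (1.3) with $\gamma=w\omega_i$, and Lemma 2 gives Theorem 1(a) for them. The uniqueness in Lemma 1 gives $\mathbf Z^w=Z^{\mathbf Q^w}$, so (3.2) becomes Theorem 1(c). It remains to prove (1.4), and to show that $\mathbf Q_i^w$ depends only on $w\omega_i$.

Fix $i$ and a weight space. For $c\ne1$, the map $f(z)\mapsto cf(z+d_i)-f(z)$ is a bijection of the space of Laurent series in $z^{-1}$. Consequently there is a unique $\widetilde{\mathbf Q}_i$, equal to $e^{-z\,s_i\omega_i(\Phi)/d_i}$ times a Laurent series over the image of $\mathcal B$, with
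$$\mathbf Q_i(z-\tfrac{d_i}2)\widetilde{\mathbf Q}_i(z+\tfrac{d_i}2)-\mathbf Q_i(z+\tfrac{d_i}2)\widetilde{\mathbf Q}_i(z-\tfrac{d_i}2)=2\sinh\tfrac{\alpha_i(\Phi)}2\;\mathbf K_i(z).\tag{4.2}$$
Comparing leading terms shows that this Laurent series is monic.

Substituting (4.2), one finds for both $\mathbf F=\mathbf Q_i$ and $\mathbf F=\widetilde{\mathbf Q}_i$ that
$$\frac{\mathbf K_i(z+\frac{d_i}2)\mathbf F(z-d_i)+\mathbf K_i(z-\frac{d_i}2)\mathbf F(z+d_i)}{\mathbf F(z)}=\frac{\mathbf Q_i(z-d_i)\widetilde{\mathbf Q}_i(z+d_i)-\mathbf Q_i(z+d_i)\widetilde{\mathbf Q}_i(z-d_i)}{2\sinh\frac{\alpha_i(\Phi)}2}.\tag{4.3}$$
By (2.4), the value of $Y_{i,-d_i/2}(1+A_{i,0}^{-1})$ on $Z^{\mathbf Q}$ is the left side of (4.3) for $\mathbf F=\mathbf Q_i$, multiplied by $\varphi_i(z-\frac{d_i}2)/\mathbf K_i(z+\frac{d_i}2)$. This value is therefore unchanged when $\mathbf Q_i$ is replaced by $\widetilde{\mathbf Q}_i$. By (2.2), so is the value of every $q$-character. This is the Weyl group symmetry of $q$-characters found by Frenkel and Hernandez [27].

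The replacement thus produces a solution of the equations of Lemma 1 with constant terms $e^{s_i\omega_j(\Phi)}$. By uniqueness it equals $\mathbf Z^{s_i}$. A monic series $q$ is determined by the ratio $q(z-\frac d2)/q(z+\frac d2)$, so
$$\mathbf Q_i^{s_i}=\widetilde{\mathbf Q}_i,\qquad\mathbf Q_j^{s_i}=\mathbf Q_j\quad(j\ne i).$$

Apply this with the twist $w^{-1}\Phi$ and conjugate by $\dot w$. We obtain $\mathbf Q_j^{ws_i}=\mathbf Q_j^w$ for $j\ne i$. The stabilizer of $\omega_j$ is generated by the $s_i$ with $i\ne j$, so $\mathbf Q_{w\omega_j}:=\mathbf Q_j^w$ is well defined. Equation (4.2) then becomes (1.4). This proves Theorem 1.

## 5 Bethe Equations

In this section $\mathfrak g$ is still arbitrary and $\mathcal H$ is a chain. Let $q=(q_i)_{i\in I}$ be a tuple of monic polynomials of degrees $m_i$. We say that $q$ *occurs* in $\mathcal H$ if it is a joint eigenvalue of the $\mathbf q_i(z)$. Since $\widetilde{\mathbf Q}_i$ is entire, (4.3) shows that such a tuple obeys the Bethe equations
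$$K_i(z+\tfrac{d_i}2)\,Q_i(z-d_i)+K_i(z-\tfrac{d_i}2)\,Q_i(z+d_i)\equiv0\pmod{q_i(z)}.\tag{5.1}$$
Call $q$ *admissible* if, for each $i$, the function $Q_i(z)$ has no common zero with $Q_i(z-d_i)N_i(z+\frac{d_i}2)$.

**Proposition 3.** *Let $q^{(n)}\to q$ be a sequence of admissible tuples of the same degrees. Suppose that $q^{(n)}$ satisfies (5.1) with $P_i$ replaced by $P_iE_i^{(n)}$. Here the $E_i^{(n)}$ are holomorphic and tend uniformly to 1 on an open disc containing the zeros of all $q_i(z\pm\frac{d_i}2)$. Then $q$ occurs in $\mathcal H$.*

In particular, every admissible solution of the Bethe equations belongs to a non-zero eigenvector.

*Proof. Step 1: long chains.* Assume that $\deg P_i\ge2m_i$ for all $i$. We show that every admissible solution of (5.1) occurs.

Keep the degrees and the twist fixed. Let $X$ be the variety of pairs $(P,q)$ such that $q$ is admissible and satisfies (5.1). For fixed admissible $q$, the left side of (5.1) is a linear map from the polynomials $P_i$ to $\mathbb C[z]/(q_i)$. The polynomials $q_i(z\pm\frac{d_i}2)$ are coprime, and the coefficient of $P_i(z+\frac{d_i}2)$ is invertible modulo $q_i$. By the Chinese remainder theorem, the map is already onto on polynomials of degree less than $2m_i$.

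Thus $X$ is a bundle of affine spaces of dimension $L-\sum m_i$ over an open subset of $\mathbb C^{\sum m_i}$. It is irreducible of dimension $L$.

On $\mathcal H_{\lambda-\sum m_i\alpha_i}$, the coefficients of the $\mathbf q_i$ are commuting matrices over $\mathbb C[a_1,\dots,a_L]$. They generate a finite torsion-free algebra over this ring. Its spectrum is the set of pairs $(a,q)$ such that $q$ occurs, and all its components have dimension $L$. Let $\Sigma$ be the image of this set under the finite map $(a,q)\mapsto(P,q)$. Then $\Sigma$ is closed and of pure dimension $L$. Its admissible part is open in $\Sigma$ and closed in $X$. If this part is non-empty, it is all of $X$.

To find an admissible point, put $a_l=s\theta_l$ with distinct $\theta_l$ and let $s\to\infty$. By (3.3), the coefficient of $z^{-r-1}$ in $\log\mathbf y_i(z)$, divided by $s^r$, tends to $\sum_l\theta_l^r\,\omega_i^{(l)}$. The superscript indicates the site on which $\omega_i$ acts.

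For each $i$ choose a set $S_i$ of $m_i$ sites of type $i$. Consider a product vector with weight $\omega_i-\alpha_i$ at the sites in $S_i$ and highest weight at all other sites. It is a joint eigenvector of the limiting operators. Joint spectra of commuting matrices vary continuously, so for $r\le\max m_i$ its eigenvalues are limits of joint eigenvalues at finite $s$.

Now $\varphi_i$ is the eigenvalue of $\mathbf y_i$ on the highest vector. Let $p_{i,r}$ be the $r$-th power sum of the roots of $q_i$. By (3.4), the coefficient of $z^{-r-1}$ in $\log(y_i/\varphi_i)$ is $-d_ip_{i,r}$ plus a linear combination of lower power sums. Therefore
$$s^{-r}p_{i,r}\to\sum_{l\in S_i}\theta_l^r.$$
The roots of $q_i$ are thus $s\theta_l+o(s)$, $l\in S_i$. All roots of all the $q_i$ move apart, and $q$ is admissible for large $s$.

*Step 2: adding and removing sites.* Put $\pi_i^{(n)}(z)=q_i^{(n)}(z-\frac{d_i}2)\,q_i^{(n)}(z+\frac{d_i}2)$, and let $r_i^{(n)}$ be the remainder of $E_i^{(n)}-1$ modulo $\pi_i^{(n)}$. Hermite's contour formula for the remainder shows that $r_i^{(n)}\to0$. The polynomial
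$$e_i^{(n)}=1+r_i^{(n)}+\tfrac1n\,\pi_i^{(n)}$$
has degree $2m_i$ and tends to 1, so all its roots tend to infinity.

Equation (5.1) involves $E_i^{(n)}$ only modulo $\pi_i^{(n)}$. Hence $q^{(n)}$ solves it for the polynomials $P_ie_i^{(n)}$, which we may rescale to be monic. By Step 1, $q^{(n)}$ occurs in $\mathcal H\otimes\mathcal H'_n$, where $\mathcal H'_n$ is a chain with sites at the roots of the $e_i^{(n)}$. The vector space underlying $\mathcal H'_n$ does not depend on $n$. Choose corresponding eigenvectors of norm one, and pass to a subsequence converging to some $v\ne0$.

On any chain, $\varphi_j^{-1}\mathbf T_{V_j}(z)$ is the twisted trace of a product of normalized rational R-matrices with arguments $z-a_l$. The factors belonging to $\mathcal H'_n$ tend to the identity. So the operator for $\mathcal H\otimes\mathcal H_n'$ tends to the operator for $\mathcal H$, tensored with 1.

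By Theorem 1(c), its eigenvalue is $Q_j^{(n)}(z-\frac{d_j}2)/Q_j^{(n)}(z+\frac{d_j}2)$ times a fixed polynomial in the shifted inverses of the rational functions (2.4). Outside a finite set of values of $z$, this tends to the same expression formed from $P$ and $q$.

Any non-zero component of $v$ in $\mathcal H$ is therefore an eigenvector of all $\mathbf T_{V_j}(z)$, with eigenvalues $\chi_q(V_j)[Z^Q]$. By the uniqueness in Lemma 1, $\mathbf Z^1$ acts on it by $Z^Q$. Hence $\mathbf q_i$ acts on it by $q_i$. ∎

## 6 Completeness

From now on $\mathfrak g$ is simply laced, and $j\sim i$ means $a_{ij}=-1$.

### The eigenspaces are one-dimensional

As in [3], we degenerate to a Weyl module. Filter $\mathcal H$ by the subspaces $(F_r\mathcal Y)v_0$. Then $\mathrm{gr}\,\mathcal H$ is a finite-dimensional $\mathfrak g[t]$-module, generated by a vector of weight $\lambda$ which is killed by $\mathfrak n_+[t]$ and $t\mathfrak h[t]$. It is therefore a quotient of the graded local Weyl module of weight $\lambda$.

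For simply laced $\mathfrak g$, this Weyl module has dimension $\prod_l\dim V_{i_l}$. It is also isomorphic to a Demazure submodule of an irreducible integrable level one module of $\widehat{\mathfrak g}$ [28, 29]. So $\mathrm{gr}\,\mathcal H$ is the whole Weyl module and embeds in the level one module. By the Frenkel–Kac construction [30], each $\mathfrak h$-weight space of the latter is a Fock space. The vectors killed by $t\mathfrak h[t]$ form a single line in it.

Let $\mathcal E$ be a joint eigenspace of $\mathcal B$. It lies in one weight space, because $\mathfrak h\subset\mathcal B$. Each $\mathbf y_i^{(n)}$ acts on $\mathcal E$ by a scalar, and so does not raise the filtration degree there. By (3.3), $t\mathfrak h[t]$ kills $\mathrm{gr}\,\mathcal E$. Hence $\dim\mathcal E=\dim\mathrm{gr}\,\mathcal E=1$.

By Theorem 1, each eigenspace gives a polynomial solution of (1.4), and this solution determines the eigenvalues of $\mathcal B$. The map in Theorem 2 is thus well defined and injective.

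### Every polynomial solution occurs

Fix a polynomial solution. As in (4.2), equation (1.4) determines $Q_{ws_i\omega_i}$ from the $Q_{w\omega_j}$. So the solution is determined by $q=(q_i)$, and it suffices to show that $q$ occurs in $\mathcal H$.

Let $\Lambda_i$ be the irreducible $G$-module with highest vector $v_i$ of weight $\omega_i$, and let $f_i$ be the Chevalley lowering generator. Denote by $\ell_i$ and $\tilde\ell_i$ the coordinates along $v_i$ and $f_iv_i$ in a weight basis. In Appendix A we construct functions $\psi_i(z)=e^{-z\Phi}p_i(z)$, where $p_i$ is a $\Lambda_i$-valued polynomial, with $\ell_i(\psi_i)=Q_i$. They have the property that, for every $g\in G$, the entire functions $Q_i^g=\ell_i(g\psi_i)$ and $\widetilde Q_i^g=\tilde\ell_i(g\psi_i)$ satisfy
$$Q_i^g(z-\tfrac12)\widetilde Q_i^g(z+\tfrac12)-Q_i^g(z+\tfrac12)\widetilde Q_i^g(z-\tfrac12)=P_i(z)\prod_{j\sim i}Q_j^g(z).\tag{6.1}$$

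*Case 1: no $\psi_i$ has a zero.* We move the solution into general position by means of $g$, in the spirit of the populations of Mukhin and Varchenko [31].

For $0\ne v\in\Lambda_i$, the function $g\mapsto\ell_i(gv)$ is irreducible in the factorial ring $\mathbb C[G]$. Indeed, it is an eigenfunction of weight $\omega_i$ for left translations by the negative Borel subgroup. Each non-constant factor would be an eigenfunction of non-zero dominant weight, and $\omega_i$ is not a sum of two such weights. Two of these functions are proportional only if they come from proportional vectors in the same module. Otherwise their common zeros have codimension at least two in $G$.

If $\psi_i(z)$ and $\psi_i(z-1)$ are proportional, then (6.1) forces $P_i(z-\frac12)=0$. Consider the analytic set
$$\Big\{(g,z):\ Q_i^g(z)=0,\quad Q_i^g(z-1)\prod_{j\sim i}Q_j^g(z+\tfrac12)=0\Big\}.$$
Its fibres over $z$ have codimension at least two in $G$, except for finitely many of codimension one. So its dimension is less than $\dim G$, and its projection to $G$ has measure zero. Let $g\to1$ along a sequence avoiding these projections for all $i$.

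Fix a large disc. By Rouché's theorem and the maximum principle, on this disc
$$Q_i^g(z)=e^{-z\omega_i(\Phi)}\,q_i^g(z)\,U_i^g(z),$$
where $q_i^g\to q_i$ is monic of degree $m_i$, and $U_i^g\to1$ uniformly. By the choice of $g$, the tuple $q^g$ is admissible.

Divide (6.1) by $U_i^g(z-\frac12)U_i^g(z+\frac12)$ and repeat the calculation (4.3). It shows that $q^g$ satisfies (5.1) with $P_i$ multiplied by
$$E_i^g(z)=\frac{\prod_{j\sim i}U_j^g(z)}{U_i^g(z-\frac12)\,U_i^g(z+\frac12)}.$$
These factors tend to 1, so $q$ occurs by Proposition 3.

*Case 2: the general case.* Let $D_i$ be the monic greatest common divisor of the components of $p_i$. The functions $\psi_i'=\psi_i/D_i$ have no zeros, and they satisfy (6.1) with $P_i$ replaced by
$$P_i'(z)=P_i(z)\,\frac{\prod_{j\sim i}D_j(z)}{D_i(z-\frac12)D_i(z+\frac12)}.\tag{6.2}$$
At any given point, one can choose $g$ so that $\prod_{j\sim i}\ell_j(g\psi_j')\ne0$. Hence $P_i'$ has no poles and is a monic polynomial. The argument of Case 1 shows that $q'=(q_i/D_i)$ occurs in a chain $\mathcal H'$ with Drinfeld polynomials $P'$.

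By (2.3), the scalar factors of $\mathcal H'$ are $\varphi_i(z)D_i(z-\frac12)/D_i(z+\frac12)$. So $\mathbf Z^1$ has the joint eigenvalue $Z^Q$ on $\mathcal H'$, where $Z^Q$ is formed from the original $P$ and $q$. Since $\mathcal B\subset\mathcal Y$, it has this eigenvalue on some composition factor of $\mathcal H'$.

Equation (6.2) says that $\Psi_{P'}=\Psi_P\prod_i\prod_aA_{i,a}^{-1}$, where $a$ runs over the roots of $D_i$. The highest $\ell$-weight of our composition factor is therefore $\Psi_P$ times a monomial in the $A_{i,a}^{-1}$. In Appendix B we show that every finite-dimensional irreducible module with such a highest $\ell$-weight is a composition factor of $\mathcal H$. Hence $Z^Q$ is a joint eigenvalue on $\mathcal H$, and $q$ occurs.

This proves Theorem 2. The Corollary follows from it and from the diagonalizability proved in Appendix C.

### Irreducible quantum spaces

The result also constrains the spectrum on the irreducible module with Drinfeld polynomials $P$. Every eigenvalue there gives a polynomial solution, by Theorem 1. Conversely, suppose that for each $i$ the polynomials $q_\gamma$, $\gamma\in W\omega_i$, of a solution have no common zero. Then the solution occurs in the irreducible module.

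Indeed, the corresponding eigenvalue of $\mathcal B$ appears on some composition factor of the chain. The Drinfeld polynomials of this factor have the form (6.2) for some $D_i$. Applying Theorem 1 to it and comparing the eigenvalues of $\mathbf Z^w$ shows that $D_i$ divides every $q_{w\omega_i}$. Thus all $D_i=1$.

## 7 Conclusions and Outlook

The operator Q-system of [2] exists for every simple Lie algebra and every regular twist. For simply laced algebras, its polynomial solutions describe the eigenstates of a chain exactly.

Several questions are not settled here. Theorem 2 is a bijection of sets, and we do not claim that (1.4) presents the Bethe algebra as a ring. We do not treat singular twists, in particular the periodic chains of the conjecture in [9]. For non-simply laced algebras the converse is proved only in the form of Proposition 3. Finally, our Q-operators are given by the recursion (3.1) and not as traces. It would be interesting to identify them with traces over the chamber modules of [11, 15], which would extend the oscillator formulas of [2] to all nodes.

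## A Vector-valued Q-functions

The functions $\psi_i$ are the Plücker coordinates of a difference oper, or fused flag, as studied in [8, 31, 32]. We need them with no non-degeneracy assumption, so we give the construction in full. Let $\mathbb K=\mathbb C((z^{-1}))$, and treat exponentials $e^{cz}$ as formal symbols until the last step. Let $N_-\subset G$ be the negative unipotent subgroup.

**Formal construction.** Split $I=I_0\sqcup I_1$ so that adjacent nodes lie in different parts. Put $\varepsilon_i=0$ on $I_0$ and $\varepsilon_i=\frac12$ on $I_1$. With $\kappa_i(z)=Q_i(z+\frac12)/Q_i(z-\frac12)$, define
$$g_i(z)=\exp\big(P_i(z)\kappa_i(z)^{-1}f_i\big)\;\kappa_i(z)^{\alpha_i^\vee}.$$
Then $g_iv_i=\kappa_iv_i+P_if_iv_i$, and $g_iv_j=v_j$ for $j\ne i$. Elements $g_i$ belonging to the same part commute. Consider the equation
$$b(z+1)=b(z)\prod_{i\in I_1}g_i(z)\prod_{i\in I_0}g_i(z+\tfrac12).\tag{A.1}$$

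Its torus part is solved by $\prod_iQ_i(z-\varepsilon_i)^{\alpha_i^\vee}=e^{-z\Phi}H(z)$, with $H$ rational. Put $b(z)=e^{-z\Phi}u(z)H(z)$ with $u\in N_-(\mathbb K)$. Then (A.1) becomes
$$e^{-\Phi}u(z+1)e^{\Phi}=u(z)\,n(z),\qquad n\in N_-(\mathbb C(z)).\tag{A.2}$$
We solve this by induction on the height of roots. For each root coordinate it prescribes $e^{\alpha(\Phi)}u_\alpha(z+1)-u_\alpha(z)$, and such an equation has a unique solution in $\mathbb K$.

Set $\psi_i(z)=b(z+\varepsilon_i)v_i=e^{-z\Phi}p_i(z)$. Then $p_i\in\Lambda_i\otimes\mathbb K$ and $\ell_i(\psi_i)=Q_i$. Put $b_i=b(z)$ for $i\in I_1$, and $b_i=b(z-\frac12)\prod_{j\in I_1}g_j(z-\frac12)$ for $i\in I_0$. In both cases (A.1) gives
$$\psi_i(z-\tfrac12)=b_iv_i,\qquad\psi_i(z+\tfrac12)=b_i(\kappa_iv_i+P_if_iv_i),\qquad\psi_j(z)=b_iv_j\quad(j\sim i).$$
The identity for generalized minors [33, Theorem 1.17] states that, for $x\in G$,
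$$\ell_i(xv_i)\,\tilde\ell_i(xf_iv_i)-\ell_i(xf_iv_i)\,\tilde\ell_i(xv_i)=\prod_{j\sim i}\ell_j(xv_j).$$
Taking $x=gb_i$ yields (6.1).

**Extremal components.** For $g=\dot w^{-1}$, equation (6.1) relates the components of weights $w\omega_i$, $ws_i\omega_i$ and $w\omega_j$. Up to a non-zero constant it is (1.4). That equation determines $q_{ws_i\omega_i}\in\mathbb K$ uniquely from the $q_{w\omega_j}$. By induction on the length of $w$, the component of $p_i$ of weight $\gamma\in W\omega_i$ is a non-zero multiple of $q_\gamma$. In particular it is a polynomial.

**The remaining components.** The vector $p_i$ is a $\mathbb K$-point of the cone $\overline{Gv_i}=Gv_i\cup\{0\}$. By the Bruhat decomposition, the extremal coordinates vanish simultaneously on this cone only at the origin. Its graded coordinate ring is therefore finite over the subring which they generate. Hence all components of $p_i$ are integral over $\mathbb C[z]$.

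It remains to see that they are rational. The map $u\mapsto(uv_i)_{i\in I}$ is a closed embedding of $N_-$. So the coordinates of $u(z)$ generate a finite extension $\mathbb K_0\subset\mathbb K$ of $\mathbb C(z)$. By (A.2), the shift $z\mapsto z+1$ is an automorphism of $\mathbb K_0$. The branch points of the extension in $\mathbb C$ form a finite set invariant under this shift, so there are none. Since $\mathbb C$ is simply connected, $\mathbb K_0=\mathbb C(z)$. The components of $p_i$ are thus rational and integral over $\mathbb C[z]$, and hence are polynomials.

## B Composition Factors of a Chain

Let $\mathfrak g$ be simply laced and write $\Psi_P=\prod Y_{i,a}^{w_{i,a}}$. Let $\Psi'=\Psi_P\prod A_{i,a}^{-v_{i,a}}$, with $v_{i,a}\ge0$, be the highest $\ell$-weight of a finite-dimensional irreducible module. Then $\Psi'$ is dominant, that is, its exponents are non-negative:
$$w_{i,a}+\sum_{j\sim i}v_{j,a}-v_{i,a-\frac12}-v_{i,a+\frac12}\ge0.\tag{B.1}$$
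We show that this module is a composition factor of the chain $\mathcal H$. The claim involves only $q$-characters, so by [22] we may use Nakajima's results for quantum loop algebras [34].

Take vector spaces $\mathsf V_{i,a}$ and $\mathsf W_{i,a}$ of dimensions $v_{i,a}$ and $w_{i,a}$. A point of the graded quiver variety is represented by a family of complexes
$$\mathsf V_{i,a+\frac12}\longrightarrow\mathsf W_{i,a}\oplus\bigoplus_{j\sim i}\mathsf V_{j,a}\longrightarrow\mathsf V_{i,a-\frac12}\tag{B.2}$$
with injective first arrows. The component $\mathsf V_{j,a}\to\mathsf V_{i,a-1/2}$ of the second arrow is, up to a fixed sign, a component of the first arrow starting at $\mathsf V_{j,a}$.

The standard module with highest $\ell$-weight $\Psi_P$ has the same composition factors as $\mathcal H$. Its $\ell$-weight space for $\Psi'$ is the homology of the subvariety on which the maps $\mathsf W\to\mathsf V$ vanish [34, §§13–14]. Moreover, every dominant $\ell$-weight of the standard module is the highest $\ell$-weight of a composition factor [34, Theorem 14.3.2]. It is therefore enough to find one point of this subvariety.

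Set the maps $\mathsf W\to\mathsf V$ to zero, and choose the first arrows in order of increasing $\mathrm{Re}\,a$. When we reach (B.2), its second arrow is already fixed. By (B.1), the kernel of that arrow has dimension at least $v_{i,a+1/2}$. Any injection of $\mathsf V_{i,a+1/2}$ into this kernel completes the step.

## C Unitary Twists

We use Drinfeld's presentation [17], with generators $x$ and $J(x)$ for $x$ in the compact real form of $\mathfrak g$. Put $x^*=-x$ and $J(x)^*=J(x)$. Besides the relations of $\mathfrak g$ and $[x,J(y)]=J([x,y])$, there are two families of relations, both with real coefficients. One equates sums of commutators $[J,J]$ with symmetrized cubic expressions in the $x$. The other equates sums of terms $[[J,J],[x,J]]$ with symmetrized expressions of type $xxJ$. Under $*$, both sides of the first change sign and both sides of the second are fixed. So $*$ extends to an antilinear anti-automorphism of $\mathcal Y$.

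The formulas $\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\frac12[x\otimes1,\Omega]$ and $\tau_aJ(x)=J(x)+ax$ show that $*$ commutes with $\Delta$ and turns $\tau_a$ into $\tau_{-\bar a}$. Let $*$ act on series coefficient by coefficient. The uniqueness of $\mathcal R$ then gives
$$\mathcal R(z)^{*\otimes*}=\mathcal R(-z)^{-1}=(S\otimes1)\mathcal R(-z),$$
where $S$ is the antipode.

Given a module $V$, choose a Hermitian form on it, and let $V'$ be the dual of the module $y\mapsto\pi_V(y^*)^\dagger$. For $\Phi^*=-\Phi$, the last formula yields $\mathbf T_V(z)^*=\mathbf T_{V'}(-z)$. Hence $\mathcal B^*=\mathcal B$.

If $\omega_k$ is minuscule, $V_k$ is irreducible over $\mathfrak g$, and $\mathrm{Hom}_{\mathfrak g}(\mathfrak g\otimes V_k,V_k)$ is one-dimensional. So $J(x)$ acts as a fixed multiple of $x$. A common shift of all sites, which only translates $z$, makes this multiple zero. Then each site, and hence $\mathcal H$, is a $*$-representation for a positive definite Hermitian form. The commutative $*$-algebra $\mathcal B$ acts on $\mathcal H$ by normal operators and is diagonalizable.
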